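\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{The optimal destabiliser of a toric surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We determine the shape of the optimal destabilising function of a toric
surface. Finitely many chords cut the moment polygon into semistable polygons,
on which the function is affine, and quadrilaterals, on which its graph is a
curved developable surface given by an explicit ODE. Pieces of the second kind
occur on smooth projective toric surfaces. This disproves Donaldson's
conjecture that an unstable polygon has a Harder-Narasimhan decomposition into
subpolygons.
\end{abstract}

\section{Introduction}

In~\cite{Don02} Donaldson translated the existence problem for extremal metrics
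on a toric manifold into a question about convex functions on the moment
polytope $P$. Write $\sigma$ for the lattice measure on $\partial P$. The
\emph{extremal affine function} $A$ is determined by requiring that
$\int_{\partial P}f\,d\sigma-\int_PAf\,dx$ vanishes for affine $f$, and we call
$P$ \emph{semistable} if this quantity is non-negative for convex $f$. In
Section~7 of~\cite{Don02} Donaldson conjectured that an unstable polygon splits
canonically into subpolygons, each either stable or a parallelogram, with the
new edges given measure zero. As in the Harder-Narasimhan filtration of a
bundle the pieces should be correctly ordered, which here means that their
extremal affine functions fit together to a concave function.

Sz\'ekelyhidi~\cite{Sz08} found the only candidate for this function. There is
a unique concave $B$ such that the functional
$L(f)=\int_{\partial P}f\,d\sigma-\int_PBf\,dx$ satisfies
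\begin{equation}\label{eq:EL}
  L(f)\geqslant 0\ \text{ for all continuous convex } f,\qquad L(B)=0,
\end{equation}
and $A-B$ is the optimal destabiliser. He showed that if $B$ is piecewise
linear, then its domains of linearity give the expected decomposition into
semistable pieces. Since then the infimum of the Calabi functional has been
identified in general (Xia~\cite{Xia}, Hisamoto~\cite{His}), and $B$ has been
related to the optimal destabilisers of Chow points (Li-Sheng-Yao~\cite{LSY},
see also~\cite{Quant}). The analogue of $B$ for Ding stability has at most one
crease (Yao~\cite{Yao}). To our knowledge, however, it has remained open
whether $B$ is piecewise linear on surfaces, and no unconditional finite
description of it has been given.

We answer both questions. By a \emph{chord} of $B$ we mean a one-dimensional
face of its graph, projected to $P$, which passes through the interior and has
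both ends on $\partial P$.

\begin{thm}\label{thm:structure}
  Let $P$ be a convex polygon, and let $\sigma$ be a positive multiple of
  length on each edge. Then finitely many non-crossing chords cut $P$ into
  pieces of the following two kinds.
  \begin{enumerate}
    \item Polygons which are semistable for the restriction of $\sigma$, and on
      which $B$ is the extremal affine function.
    \item \emph{Ruled quadrilaterals}. These have two opposite sides on
      non-parallel edges of $P$, and are swept out by chords which move
      according to the ODE~(\ref{eq:ODE}). On them $B$ is real analytic and its
      Hessian has rank one at every point.
  \end{enumerate}
\end{thm}

\begin{thm}\label{thm:example}
  Every smooth projective toric surface has an iterated equivariant blowup on
  which a ruled quadrilateral occurs for a non-empty open set of K\"ahler
  classes. In particular there are smooth polarised toric surfaces for which
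  $B$ is not piecewise linear. Their polygons have no decomposition into
  semistable subpolygons whose extremal affine functions form a concave
  function.
\end{thm}

The guiding idea comes from Sz\'ekelyhidi's work~\cite{Sz09} on a ruled surface
over a curve of genus two. There the momentum profile is allowed to vanish on
a whole interval. On such an interval the scalar curvature is forced to be
$-2/(1+\tau)$, and the degenerate metric is recognised as the minimiser because
its scalar curvature is concave. Over a rational curve the forced function is
convex instead, which suggests that nothing similar can happen on a toric
surface. We will see that concavity can be restored by letting the collapsing
direction rotate.

In Section~\ref{sec:optimal} we recall the variational description of $B$, and
use Strassen's theorem to localise~(\ref{eq:EL}) to the sets on which $B$ is
affine. In Section~\ref{sec:creases} we show that the creases of $B$ run from
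boundary to boundary. Where $B$ is positive this is an argument of
Donaldson~\cite{Don02}. For affine densities his positivity assumption was
removed by Wang-Zhou~\cite{WZ}. Our density is only concave, and we use a
reflection property of its negative values.

In Section~\ref{sec:edges} we study the chords joining two given edges and
prove Theorem~\ref{thm:structure}. Everything there is governed by one
quadratic polynomial. For affine densities, related computations on
quadrilaterals appear in Legendre~\cite{Leg},
Apostolov-Calderbank-Gauduchon~\cite{ACG} and Sektnan~\cite{Sek}. In
Section~\ref{sec:explicit} we write down a concave solution of the ODE, and in
Section~\ref{sec:toric} we use Theorem~\ref{thm:structure} to show that it
persists on nearby Delzant polygons. This last step is by compactness, so it
gives no bound on the number of blowups in Theorem~\ref{thm:example}.

\section{The optimal function}\label{sec:optimal}

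A \emph{weighted polygon} is a compact convex polygon $P$, with interior
$P^\circ\neq\emptyset$, together with a non-zero measure $\sigma$ on
$\partial P$ which is a non-negative multiple of length on each edge. Let
$\mathcal{C}$ be the set of upper semicontinuous concave functions
$P\to[-\infty,\infty)$ which are finite on $P^\circ$, and define
\[ \mathcal{E}(g)=\frac12\int_Pg^2\,dx-\int_{\partial P}g\,d\sigma. \]
The first part of the following is due to Sz\'ekelyhidi~\cite{Sz08} for moment
polytopes. We give the proof since we need zero weights and varying polygons.

\begin{prop}\label{prop:exist}
  The functional $\mathcal{E}$ has a unique minimiser $B\in\mathcal{C}$, and
  this is the only element of finite energy satisfying~(\ref{eq:EL}). If
  $P_j\to P$ in the Hausdorff sense and $\sigma_j\to\sigma$ weakly, then
  $B_j\to B$ locally uniformly in $P^\circ$.
\end{prop}
\begin{proof}
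  Integrating $g(x)\leqslant 2g(\frac{x+y}2)-g(y)$ over $y$ gives
  $|P|\sup g\leqslant 9\Vert g\Vert_{L^1}$, so an upper bound on the energy
  bounds the $L^2$-norm. Suppose that $g_j$ are concave functions on $P_j$ of
  bounded energy. A subsequence converges locally uniformly in $P^\circ$ to
  some $g\in\mathcal{C}$. Write $g$ as a decreasing limit of functions
  $g^{(N)}$, each the minimum of finitely many tangent planes at points of
  differentiability. For fixed $N$ we have $g_j\leqslant g^{(N)}+o(1)$
  uniformly on $P_j$. Together with Fatou's lemma this gives
  $\mathcal{E}(g)\leqslant\liminf\mathcal{E}_j(g_j)$.

  Taking a constant sequence of polygons we obtain a minimiser, which is unique
  by strict convexity. In general
  $\limsup\mathcal{E}_j(B_j)\leqslant\mathcal{E}(B^{(N)})$, and the right side
  tends to $\mathcal{E}(B)$. So every limit of the $B_j$ is $B$.

  The variations $B-\epsilon f$ and $(1\pm\epsilon)B$ give~(\ref{eq:EL}).
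  Conversely~(\ref{eq:EL}) implies $L(g)\leqslant0$ for $g$ of finite energy,
  by using the $g^{(N)}$, and we have
  \[ \mathcal{E}(g)-\mathcal{E}(B)=\frac12\int_P(g-B)^2\,dx+L(B)-L(g).
  \qedhere \]
\end{proof}

Since $\int_PB\,dx=\sigma(\partial P)>0$, the convex set
$\Omega=\{x\in P^\circ: B(x)>0\}$ is non-empty, and $\{B=0\}$ has measure zero.

The \emph{cell} of an affine function $\Lambda\geqslant B$ is the compact
convex set $C_\Lambda=\{\Lambda=B\}$. We write $\Lambda_x$ for the tangent plane
at a point $x$ where $B$ is differentiable. Call a segment \emph{straight} if
$B$ is affine on it. We will often use the following observation.
\begin{equation}\label{eq:star}
  \text{A cell containing an interior point of a straight segment contains all
  of it.}
\end{equation}

\begin{lem}\label{lem:local}
  There is a measure $\Pi$ on $P\times\partial P$, with second marginal
  $\sigma$, concentrated on pairs $(x,y)$ with $y\in C_{\Lambda_x}$, and with
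  the following property. If $g(\Lambda,y)$ is bounded and measurable, and is
  continuous and convex in $y\in P$, then
  \[ \int_P B(x)\,g(\Lambda_x,x)\,dx\leqslant\int g(\Lambda_x,y)\,d\Pi(x,y). \]
  Equality holds if each $g(\Lambda_x,\cdot)$ is affine on $C_{\Lambda_x}$.
\end{lem}
\begin{proof}
  Let $\mu_1=B_+dx$ and $\mu_2=B_-dx+\sigma$. By~(\ref{eq:EL}) we have
  $\int f\,d\mu_1\leqslant\int f\,d\mu_2$ for continuous convex $f$. For finite
  measures on a compact convex set related in this way, Strassen's
  theorem~\cite{Str} provides a measurable family of probability measures
  $\pi_x$, with barycentre $x$, such that $\mu_2=\int\pi_x\,d\mu_1(x)$. We have
  \[ \iint\big(\Lambda_x(y)-B(y)\big)\,d\pi_x(y)\,d\mu_1(x)=-L(B)=0, \]
  so $y\in C_{\Lambda_x}$ for almost all pairs. As $\mu_2$ is absolutely
  continuous in $P^\circ$, almost all pairs with $y\in P^\circ$ have
  $\Lambda_y=\Lambda_x$. Now apply Jensen's inequality to $g(\Lambda_x,\cdot)$
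  and $\pi_x$, integrate over $x$, and move the pairs with $y\in P^\circ$ to the
  left hand side. The remaining pairs define $\Pi$.
\end{proof}

\section{Creases}\label{sec:creases}

The \emph{face} of $x\in P^\circ$ is the union of $x$ and all straight segments
which contain $x$ in their interior. It is the projection of a face of the
closed convex set below the graph of $B$. We call a face of dimension zero a
\emph{corner}, and a face of dimension one a \emph{crease}. An endpoint of a
crease is either a corner or a point of $\partial P$. If a straight segment and
a crease have a common interior point, then the segment lies in the crease.

\begin{lem}[cf. Donaldson~\cite{Don02}]\label{lem:corner}
  There are no corners in $\Omega$.
\end{lem}
\begin{proof}
  Take a closed disc $D\subset\Omega$ centred at a corner $o$. Since
  $(o,B(o))$ is an extreme point, there is an affine $\Lambda$ with $\Lambda>B$
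  on $\partial D$ and $\Lambda(o)<B(o)$. The convex set $\{B>\Lambda\}$ lies in
  $D$, where $\Lambda>0$. So $\min(B,\Lambda)$ has less energy than $B$.
\end{proof}

To treat the negative values of $B$ we reflect them.

\begin{lem}\label{lem:reflect}
  If $x\in P^\circ$ and $B(x)<0$, then there is a straight segment $[x,x']$ in
  $P$ with $B(x')=-B(x)$.
\end{lem}
We call such an $x'$ a \emph{partner} of $x$. If $x_j\to x$ and partners $x_j'$
converge to $x'$, then $x'$ is a partner of $x$, because $B$ is continuous in
$P^\circ$ and along closed segments.
\begin{proof}
  Let $m_\Lambda$ and $M_\Lambda$ be the minimum and maximum of $\Lambda$ on
  its cell. By the preceding remark it is enough to show that
  $m_{\Lambda_x}\geqslant-M_{\Lambda_x}$ for almost every $x$.

  Let $\psi(\Lambda)\geqslant0$ be bounded and measurable with bounded support.
  The equality case of Lemma~\ref{lem:local}, applied to $\psi(\Lambda)$ and to
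  $\psi(\Lambda)(M_\Lambda-\Lambda(y))$, gives
  \begin{equation}\label{eq:two}
    \int_P\psi(\Lambda_x)B\,dx\geqslant0,\qquad
    \int_P\psi(\Lambda_x)B\,(M_{\Lambda_x}-B)\,dx\geqslant0.
  \end{equation}
  The first inequality shows that $M_{\Lambda_x}>0$ almost everywhere. It
  remains to consider cells with $m<-M<0$. They have dimension one or two.

  We claim that Lebesgue measure, conditioned on almost any such cell, is
  pushed forward by $B$ to a measure $\omega(y)\,dy$ on $[m,M]$ with $\omega$
  concave. This is clear for the countably many cells of dimension two. Those
  of dimension one have disjoint interiors by~(\ref{eq:star}). Divide them into
  countably many families, such that the members of a family all cross two
  fixed parallel lines. In suitable coordinates these lines are $x_1=0$ and
  $x_1=1$, and we write $y_0,y_1$ for the heights of the crossings. As the
  segments do not cross each other, $y_0$ and $y_1$ are non-decreasing
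  $1$-Lipschitz functions of $\tau=y_0+y_1$. By the area formula, Lebesgue
  measure on the union of the family is
  $((1-x_1)\dot y_0+x_1\dot y_1)\,dx_1\,d\tau$, the density being non-negative
  because the segments remain ordered. It is affine along each segment, which
  proves the claim. (See Caravenna-Daneri~\cite{CD} for such disintegrations in
  general.)

  Since $m<-M$, the ratio $\omega(y)/(y+M)$ is decreasing on $(-M,M)$. The
  function $y(M^2-y^2)$ is odd, so
  \[ \int_{-M}^My(M-y)\,\omega(y)\,dy\leqslant0. \]
  The integral over $[m,-M]$ is strictly negative. By the second inequality
  in~(\ref{eq:two}), these cells therefore cover a null set.
\end{proof}

\begin{prop}\label{prop:ends}
  A crease which meets $\Omega$ is a chord.
\end{prop}
\begin{proof}
  Suppose that such a crease $\Gamma$ has an endpoint $o\in P^\circ$. By
  Lemma~\ref{lem:corner} we have $B(o)\leqslant0$. So $B$ increases strictly
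  along $\Gamma$, and the other endpoint is on $\partial P$. Choose coordinates
  with $o=0$ and $\Gamma$ on the positive $x_1$-axis. Every point of $P^\circ$
  on the axis with $B>B(o)$ is an interior point of $\Gamma$.

  We first find a point with partners on both sides of $\Gamma$. By concavity
  and continuity $B$ is strictly increasing in $x_1$ near $o$. In a suitable
  small rectangle around $o$ the level set $\{B=B(o)\}$ is therefore a graph
  over the $x_2$-axis, and the part $U$ of the rectangle where $B<B(o)$ is
  connected. If $x\in U$ has partner $x'$, the point $x''=(x+3x')/4$ lies in
  $\Omega$. It is not on the axis, since otherwise $[x,x']\subset\Gamma$. Call
  $x'$ \emph{upper} or \emph{lower} according to the side on which $x''$ lies.
  The points with an upper partner and those with a lower partner form two
  closed subsets of $U$, which cover $U$ by Lemma~\ref{lem:reflect}.

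  Both subsets are non-empty. Indeed, let $x_j\in U$ converge to a point $z$
  above the axis with $B(z)=B(o)$, and suppose that all the $x_j$ have lower
  partners $x_j'$. The segment $[x_j,x_j']$ crosses the axis at a point $y_j$
  which is not interior to $\Gamma$, so
  \[ B(x_j)\leqslant B(y_j)\leqslant B(o)\leqslant0. \]
  Hence $y_j\to o$, and $y_j$ lies in the first half of the segment. In the
  limit $[z,-z]$ is straight, which is impossible as $o$ is a corner. The same
  argument works below the axis. Since $U$ is connected, some $x\in U$ has an
  upper partner $x^+$ and a lower partner $x^-$.

  Let $T$ be the triangle with vertices $x,x^+,x^-$. It is non-degenerate by
  the concavity of $B$. Joining the two points $x''$, we see that the interior
  of $T$ contains an interior point $y$ of $\Gamma$. In particular $B$ is not
  affine on $T$. Choose supporting functions $\Lambda^\pm$ at the midpoints of
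  $[x,x^\pm]$. They are distinct, and their cells $C^\pm$ contain these two
  sides of $T$. Let $W=T\setminus(C^+\cup C^-)$, and let $r$ be the affine
  function with $r(x)=0$ and $r(x^\pm)=1$.

  Let $G$ be the set of tangent planes at points of differentiability in the
  interior of $W$. If $\Lambda\in G$ is tangent at such a point $z$, then
  $C_\Lambda\cap\{r<1\}\subset T$. For otherwise a straight segment from $z$
  would leave $T$ through one of the sides $[x,x^\pm]$, and~(\ref{eq:star})
  would give $z\in C^\pm$. Since $T\cap\{r<1\}$ does not meet $\partial P$,
  Lemma~\ref{lem:local} with $g=\mathbf{1}_G(\Lambda)(1-r)_+$ gives
  \begin{equation}\label{eq:wedge}
    \int_WB\,(1-r)\,dx\leqslant0.
  \end{equation}

  On the other hand $B\geqslant b(2r-1)$ on $T$, where $b=-B(x)$. The length
  $\omega(r)$ of the slice of $W$ at level $r$ is obtained from that of $T$ by
  subtracting two concave functions, as $C^+\cap C^-$ lies in a line. So
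  $\omega$ is convex and tends to zero at $r=0$, and $\omega(r)/r$ is
  non-decreasing. It follows that
  \[ \int_0^1(2r-1)(1-r)\,\omega(r)\,dr\geqslant0. \]
  Comparing with~(\ref{eq:wedge}) we find $B=b(2r-1)$ almost everywhere on $W$.

  If $W$ has positive area, the non-negative concave function $B-b(2r-1)$
  vanishes at an interior point of $T$, and so $B$ is affine on $T$. We have
  excluded this. Otherwise $B=\min(\Lambda^+,\Lambda^-)$ on $T$. The crease
  through $y$ then contains $T\cap\{\Lambda^+=\Lambda^-\}$, and so it contains
  $x$. This contradicts $B(x)<B(o)$.
\end{proof}

For a polygon $V\subset P$ we write
$L_V(f)=\int_{V\cap\partial P}f\,d\sigma-\int_VBf\,dx$.

\begin{prop}\label{prop:chords}
  The union $Z$ of all the chords is closed in $P^\circ$, and $B$ is affine on
  each component of $P^\circ\setminus Z$. If a polygon $V$ is cut out of $P$ by
  finitely many chords, then $L_V$ vanishes on affine functions and is
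  non-negative on continuous convex functions.
\end{prop}
\begin{proof}
  A limit of chords which meets $P^\circ$ is straight, has its ends on
  $\partial P$, and avoids the interior of every two-dimensional face. So it is
  a chord. Each component $V$ of $P^\circ\setminus Z$ is convex. By
  Lemma~\ref{lem:corner} and Proposition~\ref{prop:ends}, $B$ is locally affine
  on the convex set $V\cap\Omega$, so it agrees there with one affine function
  $\Lambda$. If $x\in V$ and $B(x)<0$, the segment from $x$ to a partner crosses
  no chord. It therefore has an interior point in $V\cap\Omega$, and
  $x\in C_\Lambda$ by~(\ref{eq:star}). Thus $B=\Lambda$ on $V$.

  Now let $\ell$ be an affine function defining a chord. Each cell
  $C_{\Lambda_x}$ lies on one side of the chord, so $L(\ell_+)=0$ by
  Lemma~\ref{lem:local}. For affine $\eta$ the function
  $L((\ell+\epsilon\eta)_+)$ then has a minimum at $\epsilon=0$, and its
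  derivative there is $L_{\{\ell\geqslant0\}}(\eta)$. By subtraction
  $L_V(\eta)=0$ for every $V$ cut out by chords.

  Finally apply Lemma~\ref{lem:local} to $\mathbf{1}_G(\Lambda)f(y)$, where $G$
  is the set of tangent planes in the interior of $V$ and $f$ is convex and
  piecewise linear. We get $\int_VBf\,dx\leqslant\int f\,d\sigma'$ for a measure
  $\sigma'\leqslant\sigma|_V$ independent of $f$. Taking $f=1$ shows that
  $\sigma'=\sigma|_V$. The general case follows by approximation.
\end{proof}

\section{Chords joining two edges}\label{sec:edges}

In this section all the weights are positive. Chords then cannot converge to a
subset of $\partial P$. For they would cut off polygons $V$ of width tending to
zero, with $\sigma(V\cap\partial P)$ bounded below by a multiple of the diameter
of $V$. This contradicts $\sigma(V\cap\partial P)=\int_VB\,dx\leqslant|V|\sup B$.

The chords joining two given closed edges $E,E'$ therefore form a compact,
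totally ordered family. Let $R$ be the region between the first and the last of
them. We call the others \emph{inner} chords, and we assume that there is at
least one. Every chord which meets the interior of $R$ is an inner chord. A
\emph{gap} is the region between two consecutive chords, and $B$ is affine on
each gap. Our aim is to show that there are no gaps.

Choose vectors $e,e'$ along $E,E'$, of unit $\sigma$-length, pointing in the
direction of the ordering. For a chord $[p,q]$ with $p\in E$ and $q\in E'$ put
\[ h=\det(e,q-p),\qquad k=\det(e',q-p),\qquad\kappa=\det(e,e'), \]
where the plane is oriented so that $h,k>0$. Define
\begin{equation}\label{eq:defs}
\begin{gathered}
  u=\tfrac1{12}B(p),\qquad v=\tfrac1{12}B(q),\qquad w=u+v,\\
  a=1-h(3u+v),\qquad c=1-k(u+3v).
\end{gathered}
\end{equation}
If $\Lambda$ is a supporting function along the chord, let $12\xi$ and $12\zeta$
be its derivatives along $e$ and $e'$. From $\kappa(q-p)=he'-ke$ we get
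\begin{equation}\label{eq:compat}
  h\zeta-k\xi=\kappa(v-u).
\end{equation}
Note also that $a/h+c/k+4w=1/h+1/k$, so $a,c,w$ cannot all vanish.

\subsubsection*{A quadratic polynomial}

Consider a second segment from $p'=p+se$ to $q'=q+te'$, with $st\geqslant0$. Set
\[ h_t=h+\kappa t,\qquad k_s=k+\kappa s,\qquad z=hs+kt+\kappa st. \]
Then $z$ is twice the signed area of the region $V$ between the two segments,
and $h_tk_s=hk+\kappa z$. Let $\ell'$ be the affine function vanishing at
$p',q'$ with $\ell'(p)=sh_t$ and $\ell'(q)=tk_s$, and put
\[ \Phi(s,t)=\int_{V\cap\partial P}|\ell'|\,d\sigma-\int_V\Lambda|\ell'|\,dx. \]
Divide $V$ into the triangles $pp'q'$ and $pq'q$, of areas $|s|h_t/2$ and
$|t|k/2$. Integrating over these we find
\[ \begin{aligned}
  2\Phi={}&h_ts^2+k_st^2-s^2h_t^2(3u+v+\xi s+\zeta t)\\
  &-tk\big[sh_t(2w+\zeta t)+tk_s(u+3v+\zeta t)\big].
\end{aligned} \]
Using~(\ref{eq:compat}) this becomes
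\[ 2\Phi=(a-\xi z)h_ts^2+(c-\zeta z)k_st^2-2w\,h_tk_s\,st=y^TG(z)\,y, \]
where $y=(s\sqrt{h_t},\,t\sqrt{k_s})$ and
\[ G(z)=\begin{pmatrix}a-\xi z&-w\sqrt{hk+\kappa z}\\
   -w\sqrt{hk+\kappa z}&c-\zeta z\end{pmatrix}. \]
The determinant
\[ D(z)=(a-\xi z)(c-\zeta z)-w^2(hk+\kappa z) \]
is a polynomial of degree at most two, in which the coefficient of $z^2$ is
$\xi\zeta$.

\begin{lem}\label{lem:sign}
  At an inner chord $G(0)$ is positive semidefinite, $a+c>0$, and
  $\xi\zeta\leqslant0$ for every supporting function.
\end{lem}
\begin{proof}
  Let $\ell(x)=\det(x-p,q-p)$ and let $\eta$ be affine. By
  Proposition~\ref{prop:chords} the function $L_R((\ell+\epsilon\eta)_+)$ is
  non-negative, and vanishes with its first derivative at $\epsilon=0$. It is
  thus the integral of $|\ell+\epsilon\eta|$ against $\sigma-B\,dx$ over the
  part of $R$ between the two lines. Divide by $\epsilon^2/2$ and let
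  $\epsilon\to0^+$. As $B$ is bounded on $R$, we obtain
  \[ 0\leqslant\frac{\eta(p)^2}h+\frac{\eta(q)^2}k
     -\int_0^1(B\eta^2)\big((1-r)p+rq\big)\,dr. \]
  (If $p$ or $q$ is a vertex of $R$, its term may be absent from the limit,
  and including it preserves the inequality.) The right side is the form $G(0)$
  evaluated on $(\eta(p)/\sqrt h,\eta(q)/\sqrt k)$. So $G(0)\geqslant0$, and its
  trace is positive since $G(0)\neq0$.

  Let $z_-<0<z_+$ correspond to the first and last chords. For each of these
  $L_V(\ell')=0$, and $\Lambda\geqslant B$ gives $\Phi\leqslant0$. So neither
  $G(z_-)$ nor $G(z_+)$ is positive definite. Suppose that $\xi\zeta>0$.
  Reversing the ordering if necessary, we can assume that $\xi,\zeta<0$. The
  diagonal entries of $G(z_+)$ are then positive, so $D(z_+)\leqslant0$. As $D$
  is strictly convex and $D(0)\geqslant0$, we have $D>0$ on $[z_-,0)$. The trace
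  of $G$ cannot vanish on this interval, and it is positive at $0$. Hence
  $G(z_-)$ is positive definite, a contradiction.
\end{proof}

\begin{lem}\label{lem:gap}
  Suppose that an inner chord bounds a gap, and let $\Lambda$ be the
  restriction of $B$ to the gap. Then $D$ vanishes identically, that is
  $\xi\zeta=0$ and
  \begin{gather}
    ac=hkw^2,\label{eq:D0}\\
    \xi c+\zeta a+\kappa w^2=0.\label{eq:D1}
  \end{gather}
  There are at most two gaps.
\end{lem}
\begin{proof}
  Let $(s,t)$ and $z_1\neq0$ correspond to the other chord bounding the gap
  $V$. Since $L_V$ vanishes on affine functions and $\ell'$ vanishes on the
  moving side of $V$, both $\Phi$ and $d\Phi$ vanish at $(s,t)$. From
  $y^TGy=0$ we get $Gy=\lambda(-y_2,y_1)$ for some $\lambda$, and then
  \[ 0=2\,d\Phi=2\lambda\,(y_1dy_2-y_2dy_1)+(y^TG'y)\,dz. \]
  Here $dz=h_t\,ds+k_s\,dt$, while
  \[ y_1dy_2-y_2dy_1=\sqrt{h_tk_s}\left(s\,\frac{h+h_t}{2h_t}\,dt
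     -t\,\frac{k+k_s}{2k_s}\,ds\right). \]
  These forms are independent, because $st\geqslant0$ and $(s,t)\neq0$. So
  $Gy=0$ and $y^TG'y=0$ at $z_1$. The adjugate of $G(z_1)$ is then a multiple
  of $yy^T$, which gives $D(z_1)=D'(z_1)=0$. Thus $D=\xi\zeta(z-z_1)^2$. By
  Lemma~\ref{lem:sign} we have $D(0)\geqslant0$ and $\xi\zeta\leqslant0$, so
  $D=0$.

  Every gap is bounded by an inner chord. The affine functions of two different
  gaps agree along a line which separates the gaps, and this line crosses both
  $E$ and $E'$. So they have different values of $\xi$ and different values of
  $\zeta$. At most one gap has $\xi=0$, and at most one has $\zeta=0$.
\end{proof}

It follows that $R$ is a finite chain of gaps and \emph{strips}, where a strip
is a region of positive area which is filled by chords.

\subsubsection*{The equation on a strip}

Parametrise the chords of a strip by twice the area swept out, which we again
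call $z$. Write their ends as $p_0+s(z)e$ and $q_0+t(z)e'$. The functions $s,t$
are non-decreasing and Lipschitz. The supporting functions along the chords are
uniformly bounded, since the midpoints stay in a compact subset of $P^\circ$.
So $u,v$ are Lipschitz too, and almost everywhere
\begin{equation}\label{eq:kin}
  h\dot s+k\dot t=1,\quad\dot h=\kappa\dot t,\quad\dot k=\kappa\dot s,\quad
  \dot u=\xi\dot s,\quad\dot v=\zeta\dot t.
\end{equation}
At the point $(1-r)p+rq$ the area element is $J\,dr\,dz$, where
$J=(1-r)h\dot s+rk\dot t$. By Proposition~\ref{prop:chords}, for almost every
$z$ and every affine $\eta$ we have
\begin{equation}\label{eq:needle}
  \int_0^1B\,\eta\,J\,dr=\dot s\,\eta(p)+\dot t\,\eta(q).
\end{equation}
Taking $\eta=1-r$ and $\eta=r$ on the chord, we see that this is equivalent to
\begin{equation}\label{eq:balance}
  a\dot s=kw\dot t,\qquad c\dot t=hw\dot s.
\end{equation}
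Hence~(\ref{eq:D0}) holds, and $w=a\dot s+c\dot t\geqslant0$. By continuity,
(\ref{eq:D0}) and $a,c,w\geqslant0$ hold on the closed strip. As $a,c,w$ do not
all vanish, $hc+ka>0$ there.

From~(\ref{eq:defs}), (\ref{eq:compat}) and~(\ref{eq:kin}) we compute
\begin{equation}\label{eq:adot}
  \dot a=-2\kappa w\dot t-\xi(3h\dot s+k\dot t),\qquad
  \dot c=-2\kappa w\dot s-\zeta(h\dot s+3k\dot t).
\end{equation}
Combining this with~(\ref{eq:balance}) gives
\begin{equation}\label{eq:constraint}
  \frac{d}{dz}\big(ac-hkw^2\big)=-3\big(\xi c+\zeta a+\kappa w^2\big).
\end{equation}
So~(\ref{eq:D1}) holds almost everywhere. We can now solve~(\ref{eq:balance})
for $\dot s,\dot t$, and (\ref{eq:compat}), (\ref{eq:D1}) for $\xi,\zeta$. The
result is the following system for $(s,t,u,v)$.
\begin{equation}\label{eq:ODE}
\begin{aligned}
  \dot s&=\frac{c+kw}{hc+ka+2hkw},&\quad\dot u&=\xi\dot s,&\quad
  \xi&=-\kappa\,\frac{hw^2+a(v-u)}{hc+ka},\\
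  \dot t&=\frac{a+hw}{hc+ka+2hkw},&\dot v&=\zeta\dot t,&
  \zeta&=-\kappa\,\frac{kw^2+c(u-v)}{hc+ka}.
\end{aligned}
\end{equation}
The denominators are positive, so the solution is real analytic up to the ends
of the strip.

Let $\Lambda_z$ be the affine function determined by $u,v,\xi,\zeta$. By
continuity it supports $B$ along the chord for every $z$. The equations for
$\dot u$ and $\dot v$ say that $\dot\Lambda_z$ vanishes at $p$ and $q$, so
\begin{equation}\label{eq:Ldot}
  \dot\Lambda_z=-12\mu\,\ell_z,\qquad\ell_z(x)=\det(x-p,q-p),
\end{equation}
for some function $\mu(z)$. Thus $\dot\xi=-\mu h$ and $\dot\zeta=-\mu k$.
By~(\ref{eq:adot}) we have
$\xi\dot c+\zeta\dot a=-2\kappa w\dot w-4\xi\zeta$, and so
differentiating~(\ref{eq:D1}) we obtain
\begin{equation}\label{eq:mu}
  \mu=-\frac{4\xi\zeta}{hc+ka},\qquad
  \frac{d}{dz}(\xi\zeta)=\frac{4(h\zeta+k\xi)}{hc+ka}\,\xi\zeta.
\end{equation}

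\begin{lem}\label{lem:strip}
  On a closed strip $\xi\zeta<0$, and the strip is a ruled quadrilateral.
\end{lem}
\begin{proof}
  If $\xi\zeta$ vanished somewhere, then by~(\ref{eq:mu}) it would vanish
  identically, and so would $\mu$. Then $B$ would be affine on a region filled
  by creases, which is absurd. So $\xi\zeta<0$ by Lemma~\ref{lem:sign}, and
  (\ref{eq:compat}) shows that $\kappa\neq0$. If $\dot t=0$ somewhere then
  $a=w=0$ there, and so $\xi=0$. Hence $\dot t>0$, and similarly $\dot s>0$. It
  follows that $J>0$, and $(z,r)$ are analytic coordinates on the closed strip.
  Finally $dB=d\Lambda_z$, so the Hessian of $B$ is
  $-12\mu J^{-1}d\ell_z\otimes d\ell_z$, with $\mu>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
  Suppose that the region $R$ of a pair of edges has an inner chord and also a
  gap. The gap is adjacent along an inner chord to another gap or to a strip.
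  The supporting functions coming from the two sides both
  satisfy~(\ref{eq:compat}) and~(\ref{eq:D1}). This linear system for
  $\xi,\zeta$ has determinant $hc+ka>0$, so the two functions are equal. For two
  gaps this contradicts the chord being a crease. For a gap and a strip it
  contradicts Lemmas~\ref{lem:gap} and~\ref{lem:strip}. So $R$ is a single ruled
  quadrilateral. Its inner chords end at interior points of $E$ and $E'$, and
  they belong to no other pair of edges.

  Now cut $P$ along the first and last chords of every pair of edges. Each
  piece is either one of these ruled quadrilaterals, or has no chord meeting its
  interior. In the second case Proposition~\ref{prop:chords} shows that it is of
  the first kind in the theorem.
\end{proof}

\section{An explicit minimiser}\label{sec:explicit}

We now run the previous section backwards. As in~\cite{Sz09}, we write down a
degenerate solution and identify it as the minimiser by checking concavity.

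Take $e=(1,0)$, $e'=(0,1)$, $p=(s,0)$ and $q=(0,t)$, so that $\kappa=1$, $h=t$
and $k=s$. Solve~(\ref{eq:ODE}), with $a,c,w$ defined by~(\ref{eq:defs}), from
the initial data
\[ s=1,\qquad t=3,\qquad u=\frac1{22},\qquad v=\frac3{22}. \]
At $z=0$ we have $a=w=\frac2{11}$ and $c=\frac6{11}$, so~(\ref{eq:D0}) holds,
and
\[ \dot s=\dot t=\frac14,\qquad\xi=-\frac7{110},\qquad\zeta=\frac1{110}. \]
The formulas for $\xi,\zeta$ imply~(\ref{eq:compat}) and~(\ref{eq:D1}). Near the
initial point Equation~(\ref{eq:D0}) defines a smooth hypersurface, since the
$u$-derivative of $ac-hkw^2$ is $-3hc-ka-2hkw\neq0$. On this hypersurface the
formulas for $\dot s,\dot t$ imply~(\ref{eq:balance}). So
by~(\ref{eq:constraint}) the vector field~(\ref{eq:ODE}) is tangent to it.
Therefore (\ref{eq:balance}), (\ref{eq:Ldot}) and~(\ref{eq:mu}) hold along our
solution, and
\[ \mu(0)=\frac7{5500}>0. \]

Choose $\delta>0$ so that $u,v,\dot s,\dot t$ and $\mu$ are positive for
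$|z|\leqslant\delta$. The segments $[p(z),q(z)]$ sweep out a quadrilateral $R$.
Let $\sigma$ be length on the two sides which lie on the axes, and zero on the
other two. Define $B=\Lambda_z$ on $[p(z),q(z)]$.

\begin{prop}\label{prop:model}
  This function $B$ is the minimiser for $(R,\sigma)$, and its Hessian has rank
  one everywhere.
\end{prop}
\begin{proof}
  If $x$ lies on the segment with parameter $z_0$, then $\ell_z(x)$ has the sign
  of $z_0-z$. By~(\ref{eq:Ldot}) the function $z\mapsto\Lambda_z(x)$ is smallest
  at $z_0$. So $B=\min_z\Lambda_z$ is concave. Its Hessian is computed as in
  Lemma~\ref{lem:strip}.

  On each segment $BJ\,dr$ is a positive measure. By~(\ref{eq:needle}) it has
  the same mass and barycentre as $\dot s\,\delta_p+\dot t\,\delta_q$. A convex
  function $f$ lies below its affine interpolation between $p$ and $q$, so
  \[ \int_0^1BfJ\,dr\leqslant\dot s\,f(p)+\dot t\,f(q), \]
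  with equality for $f=-B$. Integrating in $z$ gives~(\ref{eq:EL}), and we
  conclude by Proposition~\ref{prop:exist}.
\end{proof}

\section{Toric surfaces}\label{sec:toric}

It remains to pass from $(R,\sigma)$ to the polygon of a smooth surface. A
priori a curved function could be the limit of piecewise linear minimisers with
more and more creases. The results of Section~\ref{sec:edges} rule this out.

\begin{prop}\label{prop:persist}
  Suppose that the minimiser for $(P,\sigma)$ has a ruled quadrilateral with
  sides on the edges $E,E'$. Let $(P_j,\sigma_j)$ have positive weights and
  converge to $(P,\sigma)$ as in Proposition~\ref{prop:exist}, and suppose that
  $P_j$ has edges $E_j\to E$ and $E_j'\to E'$. Then $B_j$ has a ruled
  quadrilateral for all large $j$.
\end{prop}
\begin{proof}
  Let $x$ be an interior point of the quadrilateral. We have $B_j\to B$ locally
  uniformly, and $B$ is not affine on any neighbourhood of $x$. By
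  Proposition~\ref{prop:chords} there are chords $\gamma_j$ of $B_j$ whose
  distance from $x$ tends to zero. Any limit of these is a straight segment for
  $B$ through $x$ with ends on $\partial P$, so it is the chord of $B$ through
  $x$. That chord ends at interior points of $E$ and $E'$. Hence $\gamma_j$
  joins $E_j$ to $E_j'$ for large $j$.

  Applying this to three points on different chords, we find that the pair
  $E_j,E_j'$ has an inner chord. By the proof of Theorem~\ref{thm:structure},
  its region is a ruled quadrilateral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
  On an edge with primitive normal vector $\nu$, the lattice measure is length
  divided by $|\nu|$. Approximate the two slanted sides of the quadrilateral $R$
  of Proposition~\ref{prop:model} by rational lines whose primitive normals have
  length tending to infinity. We obtain rational quadrilaterals $R_j\to R$, with
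  two sides on the axes, whose lattice measures converge to $\sigma$.

  Choose a smooth fan refining both the normal fan of $R_j$ and the fan of the
  given surface. It defines an iterated equivariant blowup $X_j$ of that surface.
  Let $\Delta_j$ be the polygon of an ample line bundle on $X_j$. For rational
  $\epsilon>0$ the Minkowski sum $R_j+\epsilon\Delta_j$ is the polygon of a
  rational K\"ahler class on $X_j$. As $\epsilon\to0$ it converges to $R_j$,
  together with its lattice measure. If $\epsilon_j\to0$ fast enough, then
  Proposition~\ref{prop:persist} applies to $P_j=R_j+\epsilon_j\Delta_j$. So
  $P_j$ has a ruled quadrilateral for large $j$.

  Fix such a $j$. Applying Proposition~\ref{prop:persist} again, with $P_j$ as
  the limit, we see that all nearby K\"ahler classes on $X_j$ have a ruled
  quadrilateral. Dilating the polygon only rescales $B$, so we also obtain
  integral classes.

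  Finally, suppose that one of these polygons were divided into semistable
  subpolygons whose extremal affine functions form a concave function. Summing
  over the pieces, that function would satisfy~(\ref{eq:EL}), so it would be $B$
  by Proposition~\ref{prop:exist}. But $B$ is not affine on any open subset of a
  ruled quadrilateral.
\end{proof}

\begin{rem}
  Let $H^{ij}$ be the inverse Hessian of the symplectic potential of a torus
  invariant metric, so that $H$ gives the lengths of the Killing fields, and
  normalise the scalar curvature as $S=-\partial_i\partial_jH^{ij}$. Integration
  by parts as in~\cite{Don02}, together with $L(B)=0$, gives
  \[ \int_PS^2\,dx-\int_PB^2\,dx=\int_P(S-B)^2\,dx-2\int_PH^{ij}B_{ij}. \]
  Both terms on the right are non-negative. By~\cite{Sz08} the left side tends
  to zero along the Calabi flow whenever the flow exists for all time. On a
  ruled quadrilateral the scalar curvature then converges in $L^2$ to a function
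  which is nowhere affine, while $H(d\ell_z,d\ell_z)$ tends to zero in $L^1$. So
  the metric collapses over an open subset of the polygon, as in the third case
  of~\cite{Sz09}. In our examples the chords are not parallel, and the
  collapsing direction in the torus varies from one chord to the next.
\end{rem}

\end{document}
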